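\documentclass{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{problem}{Problem}

\begin{document}

\title[Products of shifted squares]{Products of shifted squares, short
multiplicative relations and Runge's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $k_0$ such that
$$
(1^2+c)(2^2+c)\cdots(k^2+c)
$$
is never a nonzero perfect power when $k\ge k_0$ and $c$ is a nonzero integer.
Earlier results required $k$ to be large in terms of $c$. We also obtain an
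Erd\H{o}s--Selfridge theorem with a single threshold for all imaginary quadratic
fields. The proofs combine short cycles in coloured graphs, Runge's method, the
recently proved zero-free half-plane for Dirichlet $L$-functions, and the
determinant method.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Erd\H{o}s and Selfridge \cite{ES}, the product
$(1+c)(2+c)\cdots(k+c)$ is not a perfect power for any $k\ge2$ and $c\ge0$. The
first quadratic case was conjectured by Amdeberhan, Medina and Moll \cite{AMM}
and settled by Cilleruelo \cite{Ci}.

\begin{thm}[Cilleruelo, 2008]
The product $(1^2+1)(2^2+1)\cdots(k^2+1)$ is a square only for $k=3$.
\end{thm}

This result concerns a single value of the shift. In the linear case each single
shift is handled, for large $k$, by Bertrand's postulate, and the whole
difficulty lies in treating all shifts together. The quadratic counterpart of the
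Erd\H{o}s--Selfridge theorem is therefore the following.

\begin{problem}
Is there an absolute constant $k_0$ such that the equation
\begin{equation}\label{main}
(1^2+c)(2^2+c)\cdots(k^2+c)=y^\ell,\qquad cy\ne0,
\end{equation}
has no solutions in integers with $\ell\ge2$ and $k\ge k_0$?
\end{problem}

Cilleruelo's theorem has been extended many times, one polynomial at a time. Fang
\cite{Fa} treated $4x^2+1$ and $2x^2-2x+1$. Yang, Togb\'e and He \cite{YTH}
showed that, for an irreducible quadratic $f$, some prime divides
$f(1)\cdots f(k)$ exactly once as soon as $k$ exceeds a bound depending on the
coefficients of $f$. Spiegelhalter and Vandehey \cite{SV} approached such
products through the equidistribution of roots of quadratic congruences. For
explicit thresholds, again depending on the constant term, see Guadalupe
\cite{Gu} and the references there. Cilleruelo's method finds a prime divisor of
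the product whose square exceeds every factor. It is of no use when $|c|$ is a
large power of $k$, and in \eqref{main} the size of $c$ is not restricted at all.
To our knowledge the problem has been open for every exponent $\ell$, although we
have not seen it recorded as a formal conjecture. We answer it affirmatively.

\begin{thm}\label{thm:main}
There is an effectively computable absolute constant $k_0$ such that \eqref{main}
has no solutions with $k\ge k_0$ and $\ell\ge2$. In all, \eqref{main} has only
finitely many integer solutions $(c,k,y,\ell)$ with $k,\ell\ge2$.
\end{thm}

Other quadratics behave in the same way, and the product is far from being a
power.

\begin{thm}\label{thm:general}
There is an absolute constant $\eta_0>0$ with the following property. Let $a\ne0$
and $b$ be integers, and let $k\ge k_0(a,b)$. For every $\ell\ge2$ and every
integer $c$ such that $f(x)=ax^2+bx+c$ is irreducible over $\Q$, at least
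$\eta_0k$ primes $p>k$ satisfy $\ell\nmid\ord_p\big(f(1)\cdots f(k)\big)$.
\end{thm}

Our next result is uniform in the field.

\begin{thm}\label{thm:fields}
There is an absolute constant $k_0$ with the following property. Let $K$ be any
imaginary quadratic field and let $\beta\notin\Z$ be an algebraic integer of $K$.
If $k\ge k_0$ and $\ell\ge2$, then $(\beta+1)(\beta+2)\cdots(\beta+k)$ is not an
$\ell$-th power in $K$. It does not even generate the $\ell$-th power of an
ideal.
\end{thm}

The condition $\beta\notin\Z$ is needed, since every negative integer is a square
in some imaginary quadratic field. All three theorems come from a statement about
individual values.

\begin{thm}\label{thm:values}
There is an absolute constant $\eta>0$ with the following property. Let $B\ge1$,
$k\ge k_0(B)$ and $\ell\ge2$. Let $f(x)=ax^2+bx+c\in\Z[x]$ be irreducible over
$\Q$, with $1\le a\le B$, and suppose that
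\begin{equation}\label{hyp}
|b|\le Bk\qquad\text{or}\qquad b^2-4ac<0 .
\end{equation}
Then, for at least $\eta k$ of the integers $i\in[1,k]$, there is a prime $p>k$
with $\ell\nmid\ord_p f(i)$. The constants are effectively computable.
\end{thm}

For arithmetic progressions, the corresponding uniform theorem was recently
proved by Xu \cite{Xu}, following work of Pratt \cite{Pr} on small exponents.
They group together terms whose smooth parts have a large common factor, and we
borrow this device in Section \ref{sec:groups}. In their setting it produces many
rational points on one curve of small height, to which Faltings' theorem or the
modular method applies. For a quadratic it produces points on a surface, so we
must bound $c$ by other means before we can use it. The main ingredients are:
\begin{itemize}
\item short linear dependencies among vectors of weight three, in the manner of
Naor and Verstra\"ete \cite{NV} and Feige \cite{Fe};
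\item Runge's method, in one and in two variables (see Levin \cite{Le} for the
method in higher dimensions);
\item the quasi-Riemann hypothesis for Dirichlet $L$-functions, proved in a
recent preprint of OpenAI \cite{OA} and stated as Theorem \ref{thm:QRH} below;
\item the determinant method of Bombieri and Pila \cite{BP}.
\end{itemize}

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:Runge} we show that
short multiplicative relations among the smooth parts of the $f(i)$ bound $c$. In
Section \ref{sec:short} we find relations good enough to bound $\log|c|$ by a
small power of $k$. This allows us, in Section \ref{sec:char}, to show that about
half of the primes up to $k$ divide no value of $f$. The smooth parts are then so
small that relations of length four exist, and Section \ref{sec:groups} deduces a
polynomial bound for $c$. Section \ref{sec:det} rules out the polynomial range
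and so proves Theorem \ref{thm:values}. The other theorems are derived in Section
\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section \ref{sec:det}, $f$ is as in Theorem \ref{thm:values} and
$k$ is sufficiently large in terms of $B$. Implied constants are absolute unless
a subscript says otherwise, and terms $o(1)$ tend to zero with $1/k$, uniformly
in $f$ and $\ell$ for fixed $B$. We may assume that $\ell$ is prime.

Put $\Delta=b^2-4ac$ and let $\beta,\beta'=(b\pm\sqrt\Delta)/2$. These are
algebraic integers, and
\begin{equation}\label{factor}
af(x)=(ax+\beta)(ax+\beta').
\end{equation}
Let $A_i$ be the largest divisor of $f(i)$ composed of primes $p\le k$. Let
$I\subseteq\{1,\dots,k\}$ be a set of indices for which
\begin{equation}\label{AY}
|f(i)|=A_iY_i^\ell,\qquad Y_i\in\Z_{>0}.
\end{equation}
We have to prove that $\#I\le(1-\eta)k$. Write
$$
H=\max(|c|,k)=k^u .
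$$
By \eqref{hyp}, both $|\Delta|$ and the $|f(i)|$ with $1\le i\le k$ are at most
$H^3$. If all the $Y_i$ equal $1$, we replace $\ell$ by $2$. Otherwise some $Y_i$
exceeds $k$. In either case
\begin{equation}\label{ell}
\ell\le3u .
\end{equation}

Let $\rho(g)$ be the number of roots of $f$ modulo $g$. Part (i) of the next
lemma is the deletion argument of Erd\H{o}s \cite{Er}.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[(i)] There is a set $E$ of at most $2\pi(k)$ indices such that, for every
prime $p\le k$,
$$
\sum_{1\le i\le k,\ i\notin E}\ord_pf(i)\le\frac{2k}{p-1}+k\ord_pa .
$$
\item[(ii)] We have $\sum_{g\le k}\rho(g)/g\ll_B(\log k)^4$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix an extension $v$ of $\ord_p$ to $\Q(\beta)$. For each
$\gamma\in\{\beta,\beta'\}$, put into $E$ an index $i_\gamma$ at which
$v(ai+\gamma)$ is largest. For the other indices,
$v(ai+\gamma)\le v(a)+v(i-i_\gamma)$. Moreover
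$\sum_{i\ne i_\gamma}v(i-i_\gamma)\le v((k-1)!)\le k/(p-1)$. Part (i) now follows
from \eqref{factor}.

If $p^e\mid f(i)$, then $v(ai+\gamma)\ge e/2$ for some $\gamma$. Two such
integers $i,i'$ with the same $\gamma$ satisfy
$v(i-i')\ge\lceil e/2\rceil-v(a)$. Hence
$\rho(p^e)\le2p^{\lfloor e/2\rfloor+v(a)}$, and the sum in (ii) is at most
$a\prod_{p\le k}(1+4/(p-1))$.
\end{proof}

To remove radicals from an equation we use
$$
\cN(z_1,\dots,z_n)=\prod_{\zeta_1^\ell=\dots=\zeta_n^\ell=1}
(\zeta_1z_1+\dots+\zeta_nz_n),
$$
which is a polynomial in $z_1^\ell,\dots,z_n^\ell$ with integer coefficients.

\begin{lem}\label{lem:Kummer}
Let $L\supseteq\C$ be a field and let $z_1,\dots,z_n\in\overline L^{\,*}$ have
their $\ell$-th powers in $L$. Suppose that $\cN(P_1z_1,\dots,P_nz_n)=0$ with
$P_t\in L$ not all zero. Then $z_t/z_{t'}\in L$ for some $t\ne t'$.
\end{lem}
\begin{proof}
The $z_t$ are linearly dependent over $L$. The Galois group of
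$L(z_1,\dots,z_n)/L$ acts on each of them through a character, and eigenvectors
with distinct characters are independent. So two of the characters agree.
\end{proof}

\begin{lem}\label{lem:BP}
A plane curve of degree $d\ge2$, irreducible over $\C$, has
$O(d^4N^{1/2}\log N)$ integer points in any square of side $N\ge2$.
\end{lem}
\begin{proof}
If the curve is defined over $\Q$, translate it and apply the bound
$O(d^3N^{1/d}(\log N+d))$ of Castryck, Cluckers, Dittmann and Nguyen
\cite[Theorem 3]{CCDN}. Otherwise its rational points also lie on a distinct
conjugate curve, and there are at most $d^2$ of them.
\end{proof}

\section{Runge's Method}\label{sec:Runge}

By a \textbf{relation} we mean a vector $e\in\Z^I$ whose entries have greatest
common divisor $1$, such that $f$ is injective on the support of $e$ and
$$
\sum_ie_i=0,\qquad\prod_iA_i^{e_i}=1 .
$$
Its \textbf{length} is $\sum|e_i|$. By \eqref{AY},
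\begin{equation}\label{power}
\prod_i|f(i)|^{e_i}=\Big(\prod_iY_i^{e_i}\Big)^\ell .
\end{equation}

\begin{prop}\label{prop:Runge}
There is an absolute constant $C_1\in\Z_{>0}$ with the following property. Let
$r$ be an integer with $4\le r\le k^{1/1000}$. If there are at least $k^{9/10}$
relations of length at most $r$ with disjoint supports, then $u\le r^{C_1}$.
\end{prop}

We use the following expansion twice. Let $U,V\in\Z[X]$ be monic of degree
$h\ge1$, with all their roots in the disc $|X|\le R/2$, where $R\ge1$. Outside
this disc write
$$
w(X)=V(X)\Big(\frac{U(X)}{V(X)}\Big)^{1/\ell}=\sum_{n\ge0}w_nX^{h-n},
\qquad w_0=1 .
$$
Then $w^\ell=UV^{\ell-1}$, and
\begin{equation}\label{coeff}
\ell^{2n}w_n\in\Z,\qquad|w_n|\le2^hR^n .
\end{equation}
The first assertion holds because $\ell^{2j}\binom{1/\ell}{j}\in\Z$. The second
is Cauchy's estimate on the circle $|X|=R$.

\subsection{One Variable}

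\begin{lem}\label{lem:one}
If $|b|\le2Bk$ and there is a relation of length at most $r$, then $u\ll r^2$.
\end{lem}
\begin{proof}
Let $e$ be the relation and $2h$ its length. Put $\varphi_i=ai^2+bi$, and take
$R=6Bk^2$ and
$$
U=\prod_{e_i>0}(X+\varphi_i)^{e_i},\qquad V=\prod_{e_i<0}(X+\varphi_i)^{-e_i}.
$$
The $\varphi_i$ that occur are distinct and some $e_i$ is prime to $\ell$, so $w$
is not a polynomial. Write $w=Q+\omega$, where $Q$ is the polynomial part, and
let $n>h$ be least with $w_n\ne0$. We have $w'/w=N/(UV)$ for a polynomial $N$ of
degree less than $2h$, and so
$$
UV\omega'-N\omega=NQ-UVQ' .
$$
The right side is a polynomial, and it is nonzero because $w/Q$ is not constant.
The left side has degree at most $3h-n-1$. Thus $n<3h$.

Suppose that $|c|>(2R\ell^2)^{3h}$. By \eqref{coeff}, the term $w_nc^{h-n}$ is
larger in absolute value than the sum of the later terms of $\omega(c)$, and
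$$
0<|\omega(c)|\le2^{h+1}R^{h+1}/|c|<\ell^{-2h}.
$$
On the other hand, the numbers $f(i)=c+\varphi_i$ all have the same sign, so
$w(c)$ is rational by \eqref{power}. Its $\ell$-th power is an integer, so
$w(c)\in\Z$. Then $\ell^{2h}\omega(c)\in\Z$, which is impossible. Hence
$H\le(2R\ell^2)^{3h}$. With \eqref{ell} this gives $u\ll r\log(3u)$, and the
lemma follows.
\end{proof}

\subsection{Two Variables: Proof of Proposition \ref{prop:Runge}}

Suppose that $u>r^{C_1}$, where $C_1$ is a large absolute constant. By Lemma
\ref{lem:one} it is enough to prove that $|b|\le2Bk$. By \eqref{hyp} we may
therefore assume that $\Delta<0$. Then $\beta'=\overline\beta$ and
\begin{equation}\label{large}
|\beta|\ge H^{1/2},\qquad\log|\beta|>\tfrac12r^{C_1}\log k .
\end{equation}

Suppose for a moment that $\ell>5r$. For each of our relations, the rational
number $\prod Y_i^{e_i}=\prod|1+ai/\beta|^{2e_i/\ell}$ has denominator at most
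$H^{3/10}$ and lies within $k^2H^{-1/2}$ of $1$. It therefore equals $1$, and
$\prod f(i)^{e_i}=1$ is a square. From here on we use only that these products
are $\ell$-th powers. So, replacing $\ell$ by $2$ if necessary, we may assume
within this proof that $\ell\le5r$.

\medskip\noindent\textbf{Step 1: auxiliary curves.}
Arrange the relations in disjoint bundles of $18$, and consider one bundle
$e^{(1)},\dots,e^{(18)}$. For $e=e^{(t)}$, form $w$ with $R=2Bk$ and
$$
U=\prod_{e_i>0}(X+ai)^{e_i},\qquad V=\prod_{e_i<0}(X+ai)^{-e_i},
$$
and put $W_t(X,Y)=w(X)w(Y)$. By \eqref{factor} and \eqref{power}, the number
$W_t(\beta,\overline\beta)=|w(\beta)|^2$ is rational. Its $\ell$-th power is an
integer, so it lies in $\Z$.

We look for $P_t\in\Z[X,Y]$, not all zero and of degree less than $r$ in each
variable, such that
$$
\Phi=P_1W_1+\dots+P_{18}W_{18}
$$
contains no monomial $X^mY^n$ with $m+n\ge0$. Only exponents $m,n\le3r/2-1$
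occur, so this imposes at most $9r^2$ linear conditions on $18r^2$ unknowns. By
\eqref{coeff}, after multiplication by $\ell^{6r}$ the conditions have integer
coefficients of size $k^{O(r)}$. Siegel's lemma gives a solution with
coefficients of size $k^{O(r)}$. We divide the $P_t$ by their greatest common
divisor. This preserves the condition on $\Phi$, because total degree is
additive. It also preserves the bound $k^{O(r)}$, by Gelfond's inequality for the
heights of factors.

Summing the terms of negative total degree with the help of \eqref{coeff}, we get
$|\Phi(\beta,\overline\beta)|\le k^{O(r)}/|\beta|<1$. This value is an algebraic
integer in an imaginary quadratic field, so it is zero. Consequently
$$
F=\cN(P_1W_1,\dots,P_{18}W_{18})\in\Z[X,Y]
$$
vanishes at $(\beta,\overline\beta)$. Up to $\ell$-th powers of rational
functions, $W_t^\ell/W_{t'}^\ell$ equals
\begin{equation}\label{ratio}
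\prod_j\big((X+aj)(Y+aj)\big)^{e_j},\qquad e=e^{(t)}-e^{(t')}.
\end{equation}
If $t\ne t'$, some $e_j$ here is prime to $\ell$, since the supports are
disjoint. Lemma \ref{lem:Kummer} with $L=\C(X,Y)$ shows that $F\ne0$. The degree
of $F$ is at most $3r(5r)^{18}\le r^{41}$. Estimating $F$ on $|X|=|Y|=1$, we see
that its coefficients are at most $\exp(r^{O(1)}\log k)$.

\medskip\noindent\textbf{Step 2: a common component.}
For each bundle choose an irreducible factor $G\in\Z[X,Y]$ of $F$ that vanishes
at $(\beta,\overline\beta)$. It satisfies bounds of the same shape. Suppose that
some $G$ involves only one variable, or that two of them are not proportional.
Then $G$ itself, or a resultant, is a nonzero integer polynomial in one variable
that vanishes at $\beta$ and has coefficients at most $\exp(r^{O(1)}\log k)$.
This contradicts \eqref{large} if $C_1$ is large.

There is therefore a curve $\Gamma$ through $(\beta,\overline\beta)$, irreducible
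over $\C$ and of degree $d\le r^{41}\le k^{1/20}$, on which every $F$ vanishes
and on which neither $X$ nor $Y$ is constant.

\medskip\noindent\textbf{Step 3: the component is a line.}
In each bundle the $P_t$ are coprime, so they do not all vanish on $\Gamma$. By
Lemma \ref{lem:Kummer}, some function \eqref{ratio} with $t\ne t'$ is an
$\ell$-th power in $\C(\Gamma)$. Choose $i$ with $\ell\nmid e_i$. Different
bundles give different $i$.

On the smooth projective model of $\Gamma$, the function $X$ has at most $d^2$
ramification points, and $Y$ has at most $d$ poles. For all but $2d^2$ of our
indices $i$ there is thus a point at which $X+ai$ has a simple zero and $Y$ is
finite. The order of \eqref{ratio} at this point is divisible by $\ell$, so some
$Y+aj$ vanishes there. Hence $\Gamma$ contains $\gg k^{9/10}$ points $(-ai,-aj)$
with $1\le i,j\le k$. By Lemma \ref{lem:BP}, $\Gamma$ is a line, and it is
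defined over $\Q$.

As $\beta$ is not real, a rational line through $(\beta,\overline\beta)$ must be
$X+Y=b$. So $b=-a(i+j)$ for some $i,j\le k$, and $|b|\le2Bk$, as required. \qed

\section{Short Relations}\label{sec:short}

We now fix the absolute constants
\begin{gather*}
C_2=4^{C_1},\qquad s=(300C_2)^2,\qquad\lambda=\frac1{300s},\\
\tau=\frac\lambda{10},\qquad\theta=\frac\lambda{8000C_1},\qquad
\eta=\frac\theta4 .
\end{gather*}
Until the end of Section \ref{sec:det} we suppose, for a contradiction, that
\begin{equation}\label{contra}
\#I>(1-\eta)k .
\end{equation}

\begin{prop}\label{prop:first}
We have $\log|\Delta|\le k^{\lambda/2000}$.
\end{prop}

We need a signed version, for parts of unequal sizes, of a result on linear
dependencies modulo $2$; compare \cite{NV,Fe}. Edge-coloured graphs are used for
this purpose in \cite{HKMMS}.

\begin{lem}\label{lem:graph}
Let $J$ be a set of sufficiently large size $m$, and let
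$(x_i,y_i,z_i)\in\cX\times\cY\times\cZ$ for $i\in J$. Suppose that
$$
\max(\#\cX,\#\cY,\#\cZ)\le\frac m{(\log m)^2},\qquad
\#\cX\cdot\#\cY\cdot\#\cZ\le\frac{m^2}{(\log m)^2}.
$$
Then there is a nonzero $e\in\Z^J$ with $\sum|e_i|\ll\log m$ whose entries sum to
zero on every fibre of each of the maps $i\mapsto x_i$, $i\mapsto y_i$ and
$i\mapsto z_i$.
\end{lem}
\begin{proof}
Write $\delta_i$ for the standard basis vectors of $\Z^J$. Take a maximal family
of disjoint pairs $\{i,j\}$ whose triples agree in at least two coordinates.
Suppose first that it has at least $m/4$ members. By symmetry, we may assume that
$m/12$ of them agree in $x$ and $y$. The edges $z_iz_j$ form a multigraph on
$\cZ$ with at least $2\#\cZ$ edges. It has a cycle of length $O(\log m)$,
possibly a loop or a double edge. The sum of the vectors $\delta_j-\delta_i$
around this cycle has the required properties.

Otherwise discard the paired indices. At least $m/2$ triples remain, and no two
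of them agree in two coordinates. Define a multigraph on $\cY\times\cZ$ as
follows. Whenever $i\ne j$ and $x_i=x_j$, join $(y_i,z_j)$ to $(y_j,z_i)$ by an
edge of colour $x_i$, and label the step in this direction by
$\delta_j-\delta_i$. A vertex and a colour determine $i$ and $j$, so the edges at
any vertex have distinct colours.

Consider the sum of the labels along a walk from $(y,z)$ to $(y',z')$. Its images
in $\Z^\cX$, $\Z^\cY$ and $\Z^\cZ$ are
\begin{equation}\label{images}
0,\qquad\delta_{y'}-\delta_y,\qquad\delta_z-\delta_{z'} .
\end{equation}
So it suffices to find a closed walk of length $O(\log m)$ with nonzero sum.

By Cauchy's inequality the degrees add up to at least $m^2/(5\#\cX)$. The average
degree is thus at least $(\log m)^2/5$, and we pass to a subgraph of minimum
degree at least $(\log m)^2/10$. Let $V_t$ be the ball of radius $t$ about one of
its vertices. For some $t\le2\log_2m$ we have $\#V_{t+1}\le2\#V_t$.

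Suppose that all closed walks of length at most $2t+3$ have sum zero. For
$v\in V_{t+1}$, let $\Psi(v)$ be the sum along a shortest path from the centre to
$v$. Then $\Psi$ is injective by \eqref{images}, and along each edge inside
$V_{t+1}$ it changes by the label of that edge. Split $\Psi$ into blocks $\Psi_x$
according to the value of $x_i$. An edge of colour $x$ changes only $\Psi_x$.

Now choose $v\in V_{t+1}$ uniformly at random, and let $\Ent$ denote entropy in
bits. The conditional entropy of $\Psi_x$, given all the other blocks, is at
least the probability that $v$ meets an edge of colour $x$ inside $V_{t+1}$. The
chain rule gives
$$
2\log_2m\ge\Ent(\Psi)\ge\sum_x\Ent\big(\Psi_x\mid(\Psi_{x'})_{x'\ne x}\big)
\ge\frac{\#V_t}{\#V_{t+1}}\cdot\frac{(\log m)^2}{10}\ge\frac{(\log m)^2}{20}.
$$
This is false for large $m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
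Let $A_i^*$ be the part of $A_i$ composed of primes exceeding $k^\theta$. By
Lemma \ref{lem:local}(i) and Mertens' estimate,
$$
\sum_{i\notin E}\log A_i^*\le(2-2\theta)k\log k+O(k).
$$
So at most $(1-\theta/2+o(1))k$ indices have $A_i^*>k^{2-\theta}$. Put
$Z=k/(\log k)^7$. The number of $i$ for which $A_i$ has a prime factor exceeding
$Z$ is at most $\sum_{Z<p\le k}2(k/p+1)=o(k)$. Also, $f$ takes no value more than
twice. By \eqref{contra} there is therefore a set $J_0\subseteq I\setminus E$ of
size at least $\theta k/10$ on which $f$ is injective, and on which $A_i^*$ is at
most $k^{2-\theta}$ and has no prime factor exceeding $Z$.

For $i\in J_0$ we can write $A_i^*=x_iy_iz_i$ with $x_i,y_i,z_i\le Z$. This is
clear if $A_i^*\le Z$. If not, let $x_i$ be the largest divisor of $A_i^*$ not
exceeding $Z$, and let $y_i$ be a prime factor of $A_i^*/x_i$. Then $x_iy_i>Z$,
and so $z_i\le k^{2-\theta}/Z\le Z$.

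Any subset of $J_0$ of size at least $k/\log k$ contains $m\gg k/(\log k)^4$
indices for which $x_i,y_i,z_i$ lie in fixed dyadic intervals $\cX,\cY,\cZ$.
These contain at most $Z$ integers each, and the product of their sizes is at
most $k^{2-\theta}$. Lemma \ref{lem:graph} gives a nonzero vector $e$, supported
in the subset and of length $O(\log k)$, with $\sum e_i=0$ and
$\prod(A_i^*)^{e_i}=1$. Removing its support and repeating, we obtain
$\gg k/\log k$ such vectors with disjoint supports.

It remains to remove the small primes. Arrange the vectors in batches of
$n=\lfloor k^{2\theta}\rfloor$. If $e$ is the sum of a subset of a batch, then
$|\sum e_i\ord_pA_i|\le k^2$ for each $p\le k^\theta$, by Lemma
\ref{lem:local}(i). Since $(3k^2)^{k^\theta}<2^n$, two subsets give the same
values at all these primes. The difference of their sums, divided by the greatest
common divisor of its entries, is a relation.

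We thus have more than $k^{9/10}$ relations of length at most
$\lfloor k^{3\theta}\rfloor$ with disjoint supports. By Proposition
\ref{prop:Runge}, $u\le k^{3\theta C_1}$. Hence
$\log|\Delta|\le3u\log k\le k^{4\theta C_1}=k^{\lambda/2000}$.
\end{proof}

\section{The Quadratic Character of $f$}\label{sec:char}

Let $\chi$ be the Kronecker symbol $(\Delta/\cdot)$. As $\Delta$ is not a square,
$\chi$ is a nonprincipal character modulo $|\Delta|$. The identity
$4af(i)=(2ai+b)^2-\Delta$ shows that no prime with $\chi(p)=-1$ divides a value
of $f$. To find enough such primes we use the following theorem of \cite{OA}; see
also \cite[Corollary 14.1]{Liu}.

\begin{thm}[OpenAI]\label{thm:QRH}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{thm}

Let $\cP$ be the set of primes $p\in(k^\lambda,k^{2\lambda}]$ with $\chi(p)=1$.

\begin{lem}\label{lem:char}
\begin{enumerate}
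\item[(i)] We have $\sum_{i\notin E}\log A_i\le(1+\lambda/100+o(1))\,k\log k$.
\item[(ii)] At least $0.45k$ of the numbers $A_1,\dots,A_k$ have a prime factor
in $\cP$.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem \ref{thm:QRH} and the functional equation, the nontrivial zeros for
the primitive character inducing $\chi$ have real parts in $[1/8,7/8]$. The
explicit formula \cite[Chapter 19]{Da}, truncated at height $x\ge2$, then gives
$$
\sum_{p\le x}\chi(p)\log p\ll x^{7/8}\log^2(|\Delta|x).
$$
Put $y=k^{\lambda/100}$ and let $y\le x\le k$. By Proposition \ref{prop:first}
the right side is $O(x^{39/40})$, and so is $\sum_{p\mid\Delta}\log p$. Thus, for
either choice of sign,
$$
\sum_{p\le x,\ \chi(p)=\pm1}\log p=\frac12\sum_{p\le x}\log p+O(x^{39/40}).
$$
Partial summation and Mertens' estimates yield
$$
\sum_{p\le k,\ \chi(p)\ne-1}\frac{2\log p}{p-1}\le\log k+\log y+O(1),\qquad
\sum_{p\in\cP}\frac2p=\log2+o(1).
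$$
The first estimate and Lemma \ref{lem:local}(i) give (i). Modulo each $p\in\cP$,
the polynomial $f$ has exactly two roots. By inclusion and exclusion, the count
in (ii) is at least
$$
\big(\log2-\tfrac12(\log2)^2+o(1)\big)k-O(k^{4\lambda})>0.45k.\qedhere
$$
\end{proof}

\section{Smooth Parts with a Large Common Factor}\label{sec:groups}

The grouping in this section follows Pratt \cite{Pr} and Xu
\cite[Lemma 2.2]{Xu}.

\begin{lem}\label{lem:gq}
For at least $\eta k$ indices $i\in I$ we can write $A_i=g_iq_i$ with integers
$g_i\le k^{1-\tau}$ and $q_i\le k^{2\lambda}$.
\end{lem}
\begin{proof}
If $A_i\le k^{1-\tau}$ for at least $\eta k$ indices in $I$, take $q_i=1$.
Otherwise at least $(1-3\eta)k$ indices in $I\setminus E$ have $A_i>k^{1-\tau}$.
Suppose that $\sigma k$ of them have $A_i>k^{1+\lambda/2}$. By Lemma
\ref{lem:char}(i),
$$
(1-3\eta)(1-\tau)+\sigma(\tau+\lambda/2)\le1+\lambda/100+o(1).
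$$
Since $\tau=\lambda/10$ and $\eta\le\lambda/100$, we get $\sigma\le1/4$. By Lemma
\ref{lem:char}(ii), at least $(0.2-2\eta)k$ indices in $I$ have both
$A_i\le k^{1+\lambda/2}$ and a prime factor $q_i\in\cP$ of $A_i$. For these,
$A_i/q_i\le k^{1-\lambda/2}$.
\end{proof}

\begin{prop}\label{prop:groups}
There are integers $0=j_1<j_2<\dots<j_s\le k^\tau$, positive integers
$m_1,\dots,m_s$, and a set $\cS$ of $\gg k^{0.99}$ integer points
$(g,i)\in[1,k]^2$ such that
\begin{equation}\label{pattern}
i+j_tg\in I,\qquad A_{i+j_tg}=gm_t\qquad(1\le t\le s).
\end{equation}
The sets $\{i+j_tg:1\le t\le s\}$ belonging to different points of $\cS$ are
disjoint. Moreover, $u\le C_2$.
\end{prop}
\begin{proof}
Keep at least half of the indices in Lemma \ref{lem:gq}, so that $f$ is injective
on them. Sort them into cells according to the values of $g_i$, of $i$ modulo
$g_i$, and of $\lfloor i/(g_ik^\tau)\rfloor$. Since $g_i\mid f(i)$, Lemma
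\ref{lem:local}(ii) bounds the number of cells by
$$
\sum_{g\le k^{1-\tau}}\rho(g)\Big(\frac{k^{1-\tau}}g+1\Big)
\ll_Bk^{1-\tau}(\log k)^4=o(k).
$$
We can therefore form $\gg k$ disjoint groups of $s$ indices, each inside one
cell. A group with least element $i$ and common factor $g$ has the form
\eqref{pattern}, with $j_t\le k^\tau$ and $m_t\le k^{2\lambda}$. There are at
most $k^{3\lambda s}=k^{0.01}$ choices for the $j_t$ and $m_t$, and we take the
most frequent one.

Two distinct points $(g,i)$ and $(g',i')$ of $\cS$ give a relation of length
four, namely
$$
A_iA_{i'+j_2g'}=A_{i'}A_{i+j_2g}.
$$
Pair off the points of $\cS$ and apply Proposition \ref{prop:Runge} with $r=4$.
This gives $u\le4^{C_1}=C_2$.
\end{proof}

\section{The Determinant Method: Proof of Theorem \ref{thm:values}}
\label{sec:det}

We now know that $|f(i)|\le k^{3C_2}$ for $1\le i\le k$, and that $\ell\le3C_2$.
Remove from $\cS$ the points for which some $i+j_tg$ lies within distance
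$k^{0.98}$ of a complex root of $f$. By disjointness there are $O(k^{0.98})$ of
them, so we still have
\begin{equation}\label{Sbig}
\#\cS\gg k^{0.99}.
\end{equation}

\begin{lem}\label{lem:cover}
The set $\cS$ lies on $O(k^{1/5})$ curves, each irreducible over $\C$ and of
degree $O(1)$.
\end{lem}
\begin{proof}
Cover $[1,k]^2$ by $O(k^{1/5})$ squares of side $k^{0.9}$. Consider a square
containing a point $(g_0,i_0)$ of $\cS$, and put
$$
\phi_t(x,y)=\left(\frac{f(i_0+j_tg_0+y+j_tx)}{f(i_0+j_tg_0)}\right)^{1/\ell},
\qquad\phi_t(0,0)=1 .
$$
For complex $x,y$ with $|x|,|y|\le k^{0.96}$, the fraction is a product of two
factors, each within $1/2$ of $1$. So $\phi_t$ is holomorphic and bounded by $2$
there, and it is positive at real points. For $(g,i)\in\cS$ in the square,
\eqref{AY} and \eqref{pattern} give
\begin{equation}\label{Yphi}
Y_{i+j_tg}=Y_{i_0+j_tg_0}\,(g_0/g)^{1/\ell}\,\phi_t(g-g_0,i-i_0).
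\end{equation}

Take any $s$ such points $(g_n,i_n)$ and consider
$D=\det\big(\phi_t(g_n-g_0,i_n-i_0)\big)_{n,t}$. Expand $\phi_t$ in powers of
$x/k^{0.96}$ and $y/k^{0.96}$. The coefficients are at most $2$ in absolute
value, and at our points both variables are at most $k^{-0.06}$. In the resulting
expansion of $D$, a term vanishes unless its $s$ monomials are distinct. At most
$s/2$ monomials have degree less than $\sqrt s/2$, so the degrees of $s$ distinct
monomials add up to at least $s^{3/2}/4$. Hence
$$
D\ll k^{-0.015s^{3/2}}=k^{-4.5C_2s}.
$$
By \eqref{Yphi}, the integer $\det(Y_{i_n+j_tg_n})$ is $D$ times a positive
factor not exceeding $k^{4C_2s}$. It must be zero, and so $D=0$.

There are therefore real numbers $c_t$, not all zero, such that $\sum c_t\phi_t$
vanishes at $(g-g_0,i-i_0)$ for every $(g,i)\in\cS$ in the square. The polynomial
$\cN(c_1\phi_1,\dots,c_s\phi_s)$ vanishes at the same points and has degree
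$O(1)$. The $2s$ linear factors of the polynomials $\phi_t^\ell$ are pairwise
non-proportional, so this polynomial is nonzero by Lemma \ref{lem:Kummer}. We
take its irreducible components.
\end{proof}

\begin{lem}\label{lem:curve}
A curve of degree $O(1)$, irreducible over $\C$, contains $O_B(k^{1/2}\log k)$
points of $\cS$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:BP} we need only consider a line through two points of $\cS$.
It has an equation $\mu g+\nu i=\kappa$ with integer coefficients of size
$O(k^2)$.

Suppose that $\nu\ne0$. At a point of $\cS$ on the line we have $g\mid f(i)$ and
$\nu i\equiv\kappa\pmod g$, so $g$ divides $a\kappa^2+b\kappa\nu+c\nu^2$. This
integer is nonzero because $f$ is irreducible, and it has size $k^{O(1)}$. There
are thus $k^{o(1)}$ possible values of $g$, and each determines $i$.

Suppose that $\nu=0$, so that $g$ is fixed. The points $(i,Y_i)$ lie on the two
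curves $f(x)=\pm gm_1y^\ell$, which are irreducible over $\C$ since $f$ has
simple roots. For two such points,
$$
|Y_i-Y_{i'}|\le\big|Y_i^{\ell/2}-Y_{i'}^{\ell/2}\big|
\le\big||f(i)|^{1/2}-|f(i')|^{1/2}\big|\ll_Bk .
$$
For the last step, note that $|f(i)-f(i')|\le2Bk^2$ if $|b|\le Bk$, while
$|f(i)|^{1/2}=|ai+\beta|/\sqrt a$ if $\Delta<0$. The points therefore lie in a
square of side $O_B(k)$, and Lemma \ref{lem:BP} applies again.
\end{proof}

Lemmas \ref{lem:cover} and \ref{lem:curve} give $\#\cS\ll_Bk^{7/10}\log k$,
contradicting \eqref{Sbig}. So \eqref{contra} is false. Every estimate used is
effective, and Theorem \ref{thm:values} is proved. \qed

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:general} and
\ref{thm:fields}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Changing the sign of $f$ if necessary, we may assume that $a>0$. Apply Theorem
\ref{thm:values} with $B=\max(a,|b|)$. We obtain at least $\eta k$ indices $i$,
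each with a prime $p_i>k$ such that $\ell\nmid\ord_{p_i}f(i)$. Discard those with
$i\le|b|$ or $p_i\le3Bk$. A prime exceeding $k$ divides at most two of
$f(1),\dots,f(k)$, so we lose only $o(k)$ indices.

Let $i$ be one of the remaining indices, and suppose that $p_i\mid f(j)$ with
$j\ne i$ and $1\le j\le k$. Then $p_i$ divides $(f(i)-f(j))/(i-j)=a(i+j)+b$,
which lies in $[1,3Bk]$. This is impossible. Hence the $p_i$ are distinct, and
each has the same order in the product as in $f(i)$. We may take
$\eta_0=\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be large. If $-c$ is not a square, apply Theorem \ref{thm:general} with
$a=1$ and $b=0$. If $c=-t^2$ with $t\ge1$, then $t>k$ because $y\ne0$. In this
case $|y|^\ell$ is the product of the $2k+1$ consecutive positive integers
$t-k,\dots,t+k$ with $t$ left out. Saradha and Shorey \cite{SS1,SS2} proved that
a product of all but one of $n$ consecutive positive integers is not a perfect
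power when $n\ge11$. This gives the first assertion.

Now fix $k$ with $2\le k<k_0$. The left side of \eqref{main} is a polynomial in
$c$ with $k$ simple roots, and it never equals $\pm1$. By Schinzel and Tijdeman
\cite{ST}, $\ell$ is bounded. By Baker \cite{Ba}, each $\ell$ with
$(k,\ell)\ne(2,2)$ gives finitely many solutions. For $k=\ell=2$ the equation is
$(2c+5)^2-4y^2=9$, which also has finitely many solutions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Suppose that the product generates the $\ell$-th power of an ideal. A prime ideal
above a rational prime $p>k$ divides at most one factor $\beta+i$, so its order
in each factor is a multiple of $\ell$. Put $f(x)=(x+\beta)(x+\overline\beta)$.
Taking norms, we find that $\ell\mid\ord_pf(i)$ for all $p>k$ and all
$1\le i\le k$. As $f$ is monic with negative discriminant, this contradicts
Theorem \ref{thm:values} with $B=1$.
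\end{proof}

\section{Concluding remarks}

Theorem \ref{thm:QRH} enters only in Lemma \ref{lem:char}, and only for real
characters. Any fixed zero-free half-plane to the left of $1$ would serve, with a
smaller value of $\theta$. We have not computed $k_0$, and the value given by our
argument is far too large to allow the solutions of \eqref{main} to be listed.

The proof of Theorem \ref{thm:general} also works with a threshold depending only
on $B$ when $|a|\le B$ and $|b|\le Bk$, provided that $f(1),\dots,f(k)$ are
distinct. Some such proviso is necessary, since a block of even length that is
symmetric about the vertex of $f$ has a square product. We do not obtain
uniformity in all three coefficients, nor Theorem \ref{thm:fields} for real
quadratic fields. Our use of Runge's method needs both roots of $f$ to be large
whenever one of them is, and this is what \eqref{hyp} guarantees.

\begin{thebibliography}{99}

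\bibitem{AMM} T. Amdeberhan, L. A. Medina and V. H. Moll, \emph{Arithmetical
properties of a sequence arising from an arctangent sum}, J. Number Theory
\textbf{128} (2008), 1807--1846.

\bibitem{Ba} A. Baker, \emph{Bounds for the solutions of the hyperelliptic
equation}, Proc. Cambridge Philos. Soc. \textbf{65} (1969), 439--444.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs
and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{CCDN} W. Castryck, R. Cluckers, P. Dittmann and K. H. Nguyen, \emph{The
dimension growth conjecture, polynomial in the degree and without logarithmic
factors}, Algebra Number Theory \textbf{14} (2020), 2261--2294.

\bibitem{Ci} J. Cilleruelo, \emph{Squares in $(1^2+1)\cdots(n^2+1)$}, J. Number
Theory \textbf{128} (2008), 2488--2491.

\bibitem{Da} H. Davenport, \emph{Multiplicative Number Theory}, 3rd ed.,
Springer, 2000.

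\bibitem{Er} P. Erd\H{o}s, \emph{On the product of consecutive integers III},
Indag. Math. \textbf{17} (1955), 85--90.

\bibitem{ES} P. Erd\H{o}s and J. L. Selfridge, \emph{The product of consecutive
integers is never a power}, Illinois J. Math. \textbf{19} (1975), 292--301.

\bibitem{Fa} J.-H. Fang, \emph{Neither $\prod_{k=1}^n(4k^2+1)$ nor
$\prod_{k=1}^n(2k(k-1)+1)$ is a perfect square}, Integers \textbf{9} (2009),
177--180.

\bibitem{Fe} U. Feige, \emph{Small linear dependencies for binary vectors of low
weight}, in Building Bridges, Bolyai Soc. Math. Stud. \textbf{19}, Springer,
2008, 283--307.

\bibitem{Gu} R. Guadalupe, \emph{A note on the squares of the form
$\prod_{k=1}^n(2k^2+l)$ with $l$ odd}, arXiv:2201.00501.

\bibitem{HKMMS} J.-T. Hsieh, P. K. Kothari, S. Mohanty, D. Munh\'a Correia and
B. Sudakov, \emph{Small even covers, locally decodable codes and restricted
subgraphs of edge-colored Kikuchi graphs}, arXiv:2401.11590.

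\bibitem{Le} A. Levin, \emph{Variations on a theme of Runge: effective
determination of integral points on certain varieties}, J. Th\'eor. Nombres
Bordeaux \textbf{20} (2008), 385--417.

\bibitem{Liu} B. Liu, \emph{Improved zero-free half-planes for the quasi-Riemann
hypothesis}, arXiv:2610.12234.

\bibitem{NV} A. Naor and J. Verstra\"ete, \emph{Parity check matrices and product
representations of squares}, Combinatorica \textbf{28} (2008), 163--185.

\bibitem{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane
$\Re s>7/8$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pr} K. Pratt, \emph{Perfect powers with small exponents from products of
terms in progression}, arXiv:2611.33008.

\bibitem{SS1} N. Saradha and T. N. Shorey, \emph{Almost perfect powers in
arithmetic progression}, Acta Arith. \textbf{99} (2001), 363--388.

\bibitem{SS2} N. Saradha and T. N. Shorey, \emph{Almost squares and
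factorisations in consecutive integers}, Compositio Math. \textbf{138} (2003),
113--124.

\bibitem{ST} A. Schinzel and R. Tijdeman, \emph{On the equation $y^m=P(x)$}, Acta
Arith. \textbf{31} (1976), 199--204.

\bibitem{SV} P. Spiegelhalter and J. Vandehey, \emph{Squares in polynomial
product sequences}, arXiv:1107.1730.

\bibitem{Xu} S. Xu, \emph{A conjecture of Erd\H{o}s on products of terms in
arithmetic progression}, arXiv:2612.26206.

\bibitem{YTH} S. Yang, A. Togb\'e and B. He, \emph{Diophantine equations with
products of consecutive values of a quadratic polynomial}, J. Number Theory
\textbf{131} (2011), 1840--1851.

\end{thebibliography}

\end{document}
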